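\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\BSO}{B\mathrm{SO}}
\newcommand{\Bord}{\operatorname{Bord}}
\newcommand{\Vect}{\operatorname{Vect}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cyc}{\operatorname{cyc}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\ov}{\overline}

\title{Classification of even-dimensional TQFTs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

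\begin{abstract}
We classify oriented topological quantum field theories with values in complex vector spaces in every even dimension $d=2n+2\geq 4$. We assume only Atiyah's axioms, and not unitarity, semisimplicity, or an extension to higher codimension. Every such theory is isomorphic to a finite direct sum of finite gauge theories. Each summand is specified by a fibration over $\BSO$ whose fibre is a connected $n$-type with finite homotopy groups, a bordism character, and an Euler term. In dimension four one obtains Dijkgraaf--Witten theories and their variants with emergent fermions. As a consequence we determine which families of scalars occur as the invariants of closed manifolds, and we show that these invariants determine the theory.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A $d$-dimensional topological quantum field theory (TQFT) in the sense of Atiyah \cite{At} is a symmetric monoidal functor $\Zc\colon\Bord_d\to\Vect_\C$ on the category of oriented bordisms. For $d=2$ this category has a short presentation, and TQFTs amount to commutative Frobenius algebras. Starting from presentations of this kind, Khovanov, Ostrik and Kononov \cite{KOK} and Carqueville, Meir and Szegedy \cite{CMS} determined which sequences of scalars are the invariants of oriented or $r$-spin surfaces in a TQFT with a suitable abelian target. The latter authors also showed that non-semisimple theories detect more than semisimple ones. For $d\geq4$ not even the closed manifolds can be classified, and the structure theory of TQFTs has relied on additional hypotheses, such as semisimplicity \cite{Re,RSP} or full locality \cite{JF}. In this paper we classify all TQFTs in even dimensions $d\geq 4$.

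We first describe the examples, which go back to Dijkgraaf and Witten \cite{DW} and Quinn \cite{Qu}, and in the generality we need to Reutter and Schommer-Pries \cite{RSP}. Write $d=2n+2$. A \textsl{gauge datum} $(B,\theta)$ consists of
\begin{itemize}
\item a fibration $B\to\BSO$ whose fibre $F_B$ is connected, with $\pi_k(F_B)$ finite for $k\leq n$ and trivial for $k>n$, and
\item a function $\theta$ on closed $d$-manifolds $X$ with a $B$-structure $\rho$, of the form $\theta(X,\rho)=\lambda^{\chi(X)}\,\omega[X,\rho]$ for some $\lambda\in\C^\times$ and some character $\omega\colon\Omega_d(B)\to\C^\times$ of the bordism group.
\end{itemize}
Two gauge data are \textsl{equivalent} if there is a homotopy equivalence over $\BSO$ which matches the functions $\theta$. Every gauge datum gives a TQFT $\Zc_{B,\theta}$, called a \textsl{finite gauge theory}. Its invariants are finite sums over the space $\Map(X,B)$ of $B$-structures:
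\begin{equation}\label{eq:gauge}
\Zc_{B,\theta}(X)=\sum_{[\rho]\in\pi_0\Map(X,B)}\theta(X,\rho)\,\prod_{i\geq1}\big|\pi_i(\Map(X,B),\rho)\big|^{(-1)^i}\,.
\end{equation}
Our main result is that there are no other indecomposable TQFTs.

\begin{theorem}\label{thm:main}
Let $d\geq4$ be even. Every TQFT $\Bord_d\to\Vect_\C$ is isomorphic to a finite direct sum of finite gauge theories $\Zc_{B,\theta}$. The gauge data that occur are unique up to order and equivalence.
\end{theorem}

For $d=4$ the fibration $B$ is the same as a finite group together with a central element of order at most two, see Example~\ref{ex:four}. We also obtain the answer to the question of \cite{KOK,CMS} in higher even dimensions, for the target $\Vect_\C$:

\begin{theorem}\label{thm:invariants}
Let $d\geq4$ be even.
\begin{enumerate}
\item A family of scalars indexed by the diffeomorphism classes of closed connected oriented $d$-manifolds consists of the invariants of a TQFT $\Bord_d\to\Vect_\C$ if and only if it is a finite sum of families of the form~\eqref{eq:gauge}.
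\item Two such TQFTs with the same invariants are isomorphic.
\end{enumerate}
\end{theorem}

Whether closed manifolds determine a TQFT was asked by Durhuus and Jonsson \cite{DJ}. Sawin \cite{Sa} showed that they do not for $d=2$, where non-semisimple Frobenius algebras contradict both theorems.

\medskip

The proof has three parts. In Section~\ref{sec:spheres} we show that for $d\geq4$ every product of two spheres defines an invertible element of the algebra $\Zc(S^{d-1})$. Here it is essential that the invariant $\Zc(Y\times S^1)$ is the dimension of a vector space, so that it satisfies inequalities. It follows that $\Zc$ depends only on stable diffeomorphism classes, which Kreck \cite{Kr} described in terms of bordism groups.

In Section~\ref{sec:reconstruction} we use this description to attach commutative algebras to spaces over $\BSO$. We construct $B$ as a space whose algebra has a maximal character, in a suitable sense, and we prove~\eqref{eq:gauge} by induction over cells.

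In Section~\ref{sec:functors} we show that an indecomposable TQFT vanishes on all negligible morphisms. It is therefore a fibre functor on a semisimple category which depends only on its invariants, and such fibre functors are unique. Section~\ref{subsec:connection} compares our results with earlier work.

\section{TQFTs, normal types and gauge theories}

We fix our conventions and recall the results that we use. Manifolds are smooth, compact and oriented, and $\ov W$ denotes $W$ with the opposite orientation.

\subsection{TQFTs and the sphere algebra}

Let $\Zc$ be a $d$-dimensional TQFT, $d\geq 4$. For a closed manifold $N$ of smaller dimension, $\Zc(-\times N)$ is again a TQFT. For a closed $(d-1)$-manifold $Y$ we set
\begin{equation}\label{eq:dim}
D(Y):=\dim\Zc(Y)=\Zc(Y\times S^1)\,.
\end{equation}

The \textsl{sphere algebra} $A=\Zc(S^{d-1})$ is a commutative Frobenius algebra. A closed connected $d$-manifold $X$ with a ball removed gives an element $\langle X\rangle\in A$, and $\langle X\#X'\rangle=\langle X\rangle\langle X'\rangle$. The trace of multiplication by $a\in A$ is the counit applied to $\langle S^1\times S^{d-1}\rangle a$. Hence $A$ is semisimple if and only if $\langle S^1\times S^{d-1}\rangle$ is invertible.

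We call $\Zc$ \textsl{simple} if $A=\C$. Direct sum decompositions of $\Zc$ correspond to those of $A$ \cite[Thm.\,1]{Sa}. So if $A$ is semisimple, then $\Zc$ is a direct sum of uniquely determined simple TQFTs, and its invariant of a closed connected manifold is the sum of theirs. If $\Zc$ is simple, then $\Zc(S^d)\neq0$, and
\begin{equation}\label{eq:simple}
\Zc(W\#W')=\Zc(S^d)^{-1}\,\Zc(W\sqcup W')\,,\qquad \Zc(S^d)\,\langle S^1\times S^{d-1}\rangle=1
\end{equation}
for all connected bordisms $W,W'$.

\begin{lemma}\label{lem:growth}
For every closed connected $(d-1)$-manifold $Y$ there is a constant $C$ with $D(\#^mY)\leq C^m$ for all $m\geq1$.
\end{lemma}

\begin{proof}
Let $\Zc'=\Zc(-\times S^1)$. Then $D(\#^mY)=\Zc'(\#^mY)$ is a fixed matrix coefficient of the $m$-th power of $\Zc'\big((S^{d-2}\times[0,1])\#Y\big)$.
\end{proof}

\subsection{Normal types}\label{subsec:types}

Let $d=2n+2$ with $n\geq1$. We work with spaces over $\BSO$. Maps, mapping spaces, fibres and pushouts are always meant in the homotopical sense and over $\BSO$. The fibre of $K\to\BSO$ is denoted $F_K$.

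A manifold $W$ is a space over $\BSO$ via its stable normal bundle, and a \textsl{$K$-structure} on $W$ is a map $W\to K$. As usual it induces structures on $\partial W$ and on $\ov W$, such that the double of $W$ is null-bordant. The bordism group of closed $d$-manifolds with $K$-structure is $\Omega_d(K)$.

For a connected space $K$, let $K\to PK\to\BSO$ be the Moore--Postnikov factorisation in which the first map is $(n+1)$-connected and $\pi_k(F_{PK})=0$ for $k>n$. Thus $P$ turns $(n+1)$-connected maps into equivalences. By a \textsl{type} we mean a space equivalent to $PK$ for a finite connected complex $K$. The space $B$ in a gauge datum is a type.

If $L$ is a type, then $\Map(PK,L)\simeq\Map(K,L)$. Hence pushouts of types are obtained by applying $P$ to ordinary pushouts. In particular, the type of a manifold $W\cup_YW'$ with connected pieces is the pushout of $PW$ and $PW'$ along $PY$. From now on $P$ is understood in all pushouts, wedges and cell attachments of types. We regard $\pt$ and $S^k$ as types by using the constant map to $\BSO$.

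A \textsl{$K$-smoothing} is a $d$-manifold $W$ with an $(n+1)$-connected $K$-structure, so that $PW\simeq K$. Two connected $d$-manifolds with the same boundary are \textsl{stably equivalent} if they become diffeomorphic relative to the boundary after connected sums with copies of $S^{n+1}\times S^{n+1}$. We allow different numbers of copies on the two sides.

\begin{theorem}[{\cite[Sect.\,3 and Thm.\,2]{Kr}}]\label{thm:kreck}
Let $K$ be a type. Every $d$-manifold with a $K$-structure is bordant, relative to its boundary, to a $K$-smoothing. Any two such $K$-smoothings are stably equivalent.
\end{theorem}

\subsection{Finite gauge theories}

A space $S$ is \textsl{$\pi$-finite} if it has finitely many components, each with finitely many non-trivial homotopy groups, all of them finite. For a function $\alpha$ on $\pi_0S$ we then set
\[
\int_S\alpha:=\sum_{[s]\in\pi_0S}\alpha(s)\prod_{i\geq1}|\pi_i(S,s)|^{(-1)^i}\,,\qquad |S|:=\int_S1\,.
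\]
All weights are positive. Fubini's theorem holds: given a map $S\to S'$ of $\pi$-finite spaces, one may integrate first over its fibres and then over $S'$ \cite[Sect.\,2.1]{RSP}. If $F_B$ is $\pi$-finite and $K$ is a finite complex, then $\Map(K,B)$ is $\pi$-finite.

\begin{proposition}\label{prop:existence}
For every gauge datum $(B,\theta)$ there is a simple TQFT $\Zc_{B,\theta}\colon\Bord_d\to\Vect_\C$ with invariants~\eqref{eq:gauge}.
\end{proposition}

\begin{proof}
By \cite[Sect.\,3 and 4]{RSP} there is an invertible theory $\mathcal W$ of $B$-manifolds, valued in super vector spaces, with invariants $\theta$. By the same reference there is an oriented theory $\Zc_{B,\theta}$, valued in super vector spaces, with invariants~\eqref{eq:gauge}. Its value on $Y$ is the colimit of the local system of super lines $\rho\mapsto\mathcal W(Y,\rho)$ on $\Map(Y,B)$.

We check that this colimit is purely even. Extend $\rho$ over $Y\times D^2$ and restrict to $Y\times S^1$. This gives a loop at $\rho$ in $\Map(Y,B)$. The supertrace of its monodromy is the value of $\theta$ on $Y\times S^1$. This value is $1$, because the manifold bounds and has Euler characteristic zero. If $\mathcal W(Y,\rho)$ is odd, the monodromy is therefore $-1$, and the component of $\rho$ does not contribute to the colimit.

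Finally, every $B$-structure on $S^1\times S^{d-1}$ extends over $S^1\times D^d$. Hence $D(S^{d-1})=|F_B|\,|\Omega F_B|=1$.
\end{proof}

\begin{example}\label{ex:four}
For $d=4$ we have $F_B=BG$ for a finite group $G$. The fibration is classified by a class in $H^2(\BSO;Z(G))$, that is, by a central element $z\in G$ with $z^2=1$. For connected $X$, formula~\eqref{eq:gauge} reads
\[
\Zc_{B,\theta}(X)=\frac{\lambda^{\chi(X)}}{|G|}\sum_\rho\omega[X,\rho]\,.
\]
Here $\rho$ runs over the homomorphisms from the fundamental group of the oriented frame bundle of $X$ to $G$ which send the generator of $\pi_1(\mathrm{SO}_4)$ to $z$. For $z=1$ we have $\Omega_4(B)\cong\Z\oplus H_4(G;\Z)$, and we obtain Dijkgraaf--Witten theories with Euler and signature factors. For $z\neq1$ the sum is over twisted spin structures, and the theory has emergent fermions.
\end{example}

\section{Invariants of products of spheres}\label{sec:spheres}

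In this section $d\geq4$ may have either parity. Our goal is the following.

\begin{proposition}\label{prop:invertible}
For every TQFT of dimension $d\geq4$ and every $1\leq j\leq d-1$, the element $\langle S^j\times S^{d-j}\rangle\in A$ is invertible. In particular, $A$ is semisimple.
\end{proposition}

Until Section~\ref{subsec:higher} we take $d=4$. We fix an algebra homomorphism $\varphi\colon A\to\C$ and write $\varphi(X)$ for $\varphi\langle X\rangle$. We have to show that $\varphi(S^1\times S^3)\,\varphi(S^2\times S^2)\neq0$.

If $W_i\colon\varnothing\to Y$ and $W'_j\colon Y\to\varnothing$ are connected bordisms and $Y\neq\varnothing$, then
\begin{equation}\label{eq:rank}
\operatorname{rank}\big(\varphi(W_i\cup_YW'_j)\big)_{i,j}\leq D(Y)\,.
\end{equation}
Indeed, after removing a ball from each $W'_j$, the matrix factors through $\Zc(Y)$. We combine this with a standard fact, which is used for a similar purpose in \cite{Sc2}. Let $\cyc(\sigma)$ be the number of cycles of a permutation $\sigma$.

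\begin{lemma}\label{lem:integer}
Let $x\in\C$. If the matrix $\big(x^{\cyc(\tau^{-1}\sigma)}\big)_{\sigma,\tau\in S_m}$ has rank less than $m!$, then $x$ is an integer and $|x|<m$.
\end{lemma}

\begin{proof}
The matrix represents multiplication by $\sum_\sigma x^{\cyc(\sigma)}\sigma=\prod_{i=1}^m(x+J_i)$ on $\C[S_m]$, where the $J_i$ are the Jucys--Murphy elements. Their eigenvalues are integers of absolute value less than $m$.
\end{proof}

\subsection{Lens spaces}

For $r\in\Z$, let $L(r)$ and $E(r)$ be the circle bundles with Euler number $r$ over $S^2$ and $T^2$, respectively. Set $Y_{r,m}=\#^m\big(L(r)\#L(-r)\big)$.

\begin{lemma}\label{lem:lens}
There is a constant $C$, independent of $r$, such that $D(Y_{r,m})\leq C^m$ for all $m\geq1$.
\end{lemma}

\begin{proof}
Let $Y$ be a closed connected $3$-manifold. Adding a small handle to $S^2\times\{\frac12\}$ gives a torus which separates the two ends of $S^2\times[0,1]$. Its preimage in $L(r)\times[0,1]$ is a separating copy of $E(r)$. Forming the connected sum with $Y$ at every level, away from the handle, we see that the cylinder over $Y\#L(r)$ factors through $Y\#E(r)$. Therefore
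\begin{equation}\label{eq:retract}
D(Y\#L(r))\leq D(Y\#E(r))\,.
\end{equation}

The manifold $E(r)$ is the mapping torus of the $r$-th power of a Dehn twist of $T^2$. Let $\delta$ be the action of this twist on $\Zc(T^2\times S^1)$. It is the image of the elementary matrix $e_{12}$ under a representation of $\mathrm{SL}_3(\Z)$. Now $e_{12}=[e_{13},e_{32}]$ commutes with $e_{13}$ and $e_{32}$, so $\delta$ has determinant $1$ on each of its generalised eigenspaces. Hence $\delta^N-1$ is nilpotent for some $N\geq1$.

Let $\kappa$ be the value of $\Zc(-\times S^1)$ on $(T^2\times[0,1])\#Y$. It commutes with $\delta$, and $D(Y\#E(r))=\tr(\kappa\delta^r)$ by~\eqref{eq:dim}. Since $\kappa\delta^r(\delta^N-1)$ is nilpotent, $D(Y\#E(r))$ depends only on $Y$ and on $r$ modulo $N$.

Applying this and~\eqref{eq:retract} to one summand at a time gives
\[
D(Y_{r,m})\leq D\big(\#^m(E(r')\#E(-r'))\big)\,,
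\]
where $0\leq r'<N$ and $r'\equiv r$ modulo $N$. Now use Lemma~\ref{lem:growth} for these finitely many $r'$.
\end{proof}

For $r\geq1$, let $L(r)^\circ$ be the lens space $L(r)$ with an open ball removed, and let
\[
S(r):=\partial\big(D^2\times L(r)^\circ\big)=\big(S^1\times L(r)^\circ\big)\cup\big(D^2\times S^2\big)\,.
\]

\begin{lemma}\label{lem:spun}
The numbers $\varphi(S(r))$, $r\geq1$, form a finite set.
\end{lemma}

\begin{proof}
Take $c$ disjoint embeddings $S^1\times D^3\to S^4$, and replace each image by $S^1\times L(r)^\circ$. We claim that the result is $\#^cS(r)$. Links of circles in $S^4$ are trivial, and $S(r)$ has an orientation-reversing diffeomorphism, so only the framings could matter. The circle action $s\cdot[u,v]=[su,v]$ on $L(r)=S^3/(\Z/r)$ is a standard rotation near the fixed point $[0,1]$. Removing an invariant ball there, we see that the diffeomorphism of $S^1\times S^2$ which changes the framing extends over $S^1\times L(r)^\circ$. This proves the claim.

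Fix disjoint embeddings $e_1^\pm,\dots,e_m^\pm\colon D^3\to\partial D^4$, where the $e_i^+$ preserve and the $e_i^-$ reverse orientation. For $\sigma\in S_m$, choose disjoint tubes $[0,1]\times D^3$ in $D^4$ which run from $e_i^-$ to $e^+_{\sigma(i)}$. Replace each tube by $[0,1]\times L(r)^\circ$. This gives a manifold $W_\sigma$ with boundary $Y_{r,m}$, and by the claim
\[
\varphi\big(W_\sigma\cup\ov{W}_\tau\big)=\varphi(S(r))^{\cyc(\tau^{-1}\sigma)}\,.
\]
Choose $m$ with $m!>C^m$, for $C$ as in Lemma~\ref{lem:lens}. By~\eqref{eq:rank} and Lemma~\ref{lem:integer}, every $\varphi(S(r))$ is an integer of absolute value less than $m$.
\end{proof}

\subsection{Group presentations}

Consider a presentation $\mathcal P=\langle x_1,\dots,x_b\mid R\rangle$, where $R$ is a finite list of words, possibly repeated or trivial. Let $M(\mathcal P)$ be the boundary of a $5$-dimensional spin handlebody which realises $\mathcal P$, with one $0$-handle, $b$ $1$-handles, and one $2$-handle for each relator. This is well defined up to diffeomorphism (cf.\ \cite{AC}), for the following reasons. Diffeomorphisms of the $1$-handlebody realise all automorphisms of the free group and all changes of spin structure. Homotopic links in its $4$-dimensional boundary are isotopic. Finally, the spin structure determines the framings.

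Set $f(\mathcal P)=\varphi(M(\mathcal P))$, and $z_r=f\langle x\mid x^r\rangle$ for $r\in\Z$. Then
\begin{equation}\label{eq:zr}
z_0=\varphi(S^1\times S^3)\,\varphi(S^2\times S^2)\,,\qquad z_1=1\,,\qquad z_{\pm r}=\varphi(S(r))\quad(r\geq1)\,.
\end{equation}
The last equation holds because $D^2\times L(r)^\circ$ is a spin handlebody which realises $\langle x\mid x^r\rangle$.

\begin{lemma}\label{lem:presentations}
\begin{enumerate}
\item The function $f$ is multiplicative under free products. It does not change if we apply an automorphism of the free group to all relators, or if we eliminate a generator $y$ by means of a relation $y=w$, where $w$ does not involve $y$.
\item There is a constant $C$ such that for every $b\geq1$ the matrix $\big(f\langle x_1,\dots,x_b\mid R,R'\rangle\big)_{R,R'}$ has rank at most $C^b$.
\end{enumerate}
\end{lemma}

\begin{proof}
The operations in (1) correspond to boundary connected sum, handle slides and handle cancellation. For (2), the boundary of the $1$-handlebody is the double of $\natural^b(S^1\times D^3)$. Place the attaching circles for $R$ in one half and those for $R'$ in the other. Then apply~\eqref{eq:rank} and Lemma~\ref{lem:growth} to $\#^b(S^1\times S^2)$.
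\end{proof}

The next lemma is modelled on McKay's proof of Cauchy's theorem and its version for Hopf algebras \cite{KSZ}.

\begin{lemma}\label{lem:congruence}
Let $\ell$ be a prime and $\zeta=e^{2\pi i/\ell}$. Then $z_\ell$ and $z_0^{\ell-1}$ lie in $\Z[\zeta]$, and they are congruent modulo $1-\zeta$.
\end{lemma}

\begin{proof}
For an automorphism $\beta$ of the free group on $x_1,\dots,x_b$, put
\[
T(\beta)=f\langle x_1,\dots,x_b\mid x_i=\beta(x_i)\text{ for all }i\rangle\,.
\]
By Lemma~\ref{lem:presentations}(1) we have $T(\gamma^{-1}\beta)=f\langle x_i,y_i\mid y_i=\beta(x_i),\,y_i=\gamma(x_i)\rangle$. Hence the matrix $(T(\gamma^{-1}\beta))_{\beta,\gamma}$ has rank at most $C^{2b}$.

The group $\Phi=\langle x_1,\dots,x_\ell\mid x_1\cdots x_\ell\rangle$ is free on $x_1,\dots,x_{\ell-1}$. Let $\alpha$ be the automorphism of order $\ell$ which permutes $x_1,\dots,x_\ell$ cyclically. Eliminating generators gives $T(\alpha)=z_\ell$, while $T(1)=z_0^{\ell-1}$.

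For $j\in(\Z/\ell)^m$ and $\sigma\in S_m$, let $\beta_{j,\sigma}$ be the automorphism of the free product of $m$ copies of $\Phi$ which maps the $i$-th copy to the $\sigma(i)$-th by $\alpha^{j_i}$. Eliminating generators along each cycle shows that $T(\beta_{j,\sigma})=\prod_cT(\alpha^{j(c)})$. Here $c$ runs over the cycles of $\sigma$, and $j(c)=\sum_{i\in c}j_i$. For $k\in\Z/\ell$ we conclude that
\[
\ell^{-m}\sum_j\zeta^{-k(j_1+\dots+j_m)}\,T\big(\beta_{0,\tau}^{-1}\,\beta_{j,\sigma}\big)=\mu_k^{\cyc(\tau^{-1}\sigma)}\,,\qquad\mu_k:=\frac1\ell\sum_{i\in\Z/\ell}\zeta^{-ki}\,T(\alpha^i)\,.
\]
This matrix has rank at most $C^{2m(\ell-1)}$, which is less than $m!$ for large $m$. So all $\mu_k$ are integers by Lemma~\ref{lem:integer}. Fourier inversion gives $z_\ell=\sum_k\mu_k\zeta^k$ and $z_0^{\ell-1}=\sum_k\mu_k$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:invertible} for $d=4$]
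We have $z_{i+j}=f\langle x,y\mid y=x^i,\,y=x^{-j}\rangle$, so the matrix $(z_{i+j})_{i,j\in\Z}$ has finite rank. Its entries lie in a finite set, by Lemma~\ref{lem:spun} and~\eqref{eq:zr}. Hence it has only finitely many distinct rows, and $r\mapsto z_r$ is periodic. By Dirichlet's theorem there is a prime $\ell$ which is congruent to $1$ modulo the period, so that $z_\ell=z_1=1$. Since $1-\zeta$ is not a unit of $\Z[\zeta]$, Lemma~\ref{lem:congruence} shows that $z_0\neq0$.
\end{proof}

\subsection{Higher dimensions}\label{subsec:higher}

\begin{proof}[Proof of Proposition~\ref{prop:invertible} for $d\geq5$]
The sphere algebra of the $4$-dimensional TQFT $\Zc(-\times S^{d-4})$ is semisimple. Removing a ball from $D^4\times S^{d-4}$ gives an algebra homomorphism $A\to\Zc(S^3\times S^{d-4})$. It has a linear left inverse, obtained by removing a ball from the second piece of $S^d=(D^4\times S^{d-4})\cup(S^3\times D^{d-3})$. So $A$ has no non-zero nilpotent elements. Thus the sphere algebra is semisimple in every dimension at least $4$, and we may assume that $\Zc$ is simple.

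By symmetry it remains to treat $3\leq j\leq d-2$, for which we adapt an argument of \cite{Re}. Put $l=d-j$. The sphere algebra of the $(j+1)$-dimensional TQFT $\Zc(-\times S^{l-1})$ is semisimple, and it contains $w=\Zc(S^j\times D^l)$. We have $w\neq0$, since glueing in $D^{j+1}\times S^{l-1}$ gives $\Zc(S^d)\neq0$. The manifold which represents $w^2$ arises from $S^j\times D^l$ by surgery on a concentric sphere $S^{l-1}\subset\pt\times D^l$ with its standard framing. It is therefore $(S^j\times D^l)\#(S^j\times S^l)$. Hence $0\neq w^2=\langle S^j\times S^l\rangle\,w$.
\end{proof}

\section{Reconstruction of the gauge datum}\label{sec:reconstruction}

From now on $d=2n+2\geq4$. The Euler characteristic is additive under composition of $d$-dimensional bordisms, so we may rescale a TQFT by $W\mapsto\lambda^{-\chi(W)}$. This multiplies $\langle S^{n+1}\times S^{n+1}\rangle$ by $\lambda^{\pm2}$. By Proposition~\ref{prop:invertible}, a simple TQFT can thus be rescaled so that $\langle S^{n+1}\times S^{n+1}\rangle=1$. We then call it \textsl{normalised}.

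We fix a normalised TQFT $\Zc$. By~\eqref{eq:simple} it takes the same value on stably equivalent bordisms.

\subsection{Algebras of insertions}

The following construction is a homotopical counterpart of the graph algebras of Freedman, Lov\'asz and Schrijver \cite{FLS}.

For a type $L$, let $T_L$ be the set of pairs $(u\colon L\to K,\,a)$, where $K$ is a type and $a\in\Omega_d(K)$, up to equivalence under $L$. We usually write $(K,a)$, and we use the same letter for a bordism class and its images. The set $T_L$ is countable. It is a commutative monoid with unit $(L,0)$ and product
\[
(K,a)\cdot(K',a')=(K\cup_LK',\,a+a')\,.
\]
Let $R_L=\C[T_L]$. A map $f\colon L\to L'$ induces an algebra homomorphism $f_*\colon R_L\to R_{L'}$ by pushout, and a linear map $f^*\colon R_{L'}\to R_L$ by precomposition. They satisfy
\begin{equation}\label{eq:projection}
f^*(f_*y\cdot y')=y\cdot f^*y'\,.
\end{equation}

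Set $I(K,a):=\langle X\rangle\in\C$, where $X$ is a closed $K$-smoothing which represents $a$. This is well defined by Theorem~\ref{thm:kreck}. It gives a linear form $I$ on every $R_L$, with $I\circ f^*=I$. We define
\[
N_L=\{y\in R_L\mid I(yy')=0\text{ for all }y'\in R_L\}\,,\qquad A_L=R_L/N_L\,,
\]
and we write $\equiv$ for equality in $A_L$. By~\eqref{eq:projection}, both $f_*$ and $f^*$ preserve the ideals $N$.

The monoids also act on bordisms. Let $W$ be a connected $d$-manifold and $t=(K,a)\in T_{PW}$. We denote by $W\#t$ a $K$-smoothing which is bordant, relative to the boundary, to the disjoint union of $W$ and a representative of $a$. It is unique up to stable equivalence, and equations between such manifolds are meant in this sense. We extend the notation linearly. If a map $f\colon L\to PW$ is understood and $y\in R_L$, we write $W\#y$ for $W\#f_*y$.

\begin{lemma}\label{lem:local}
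\begin{enumerate}
\item We have $(W\#t)\#t'=W\#tt'$ for $t,t'\in T_{PW}$.
\item If $W=W_1\cup_YW_2$ with $W_1$ connected, and $t\in T_{PW_1}$, then $W\#t=(W_1\#t)\cup_YW_2$.
\item If $X$ is closed and connected, and $y\in R_{PX}$, then $\Zc(X\#y)=\Zc(S^d)\,I\big((PX,[X])\cdot y\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) and (2), both sides are smoothings in the same pushout type, because $(n+1)$-connected maps are stable under pushout. They have the same structure on the boundary and the same relative bordism class. So Theorem~\ref{thm:kreck} applies. Part (3) restates the definition of $I$.
\end{proof}

\begin{lemma}\label{lem:handlebody}
Let $H$ be a connected $d$-manifold built from handles of index at most $n$. Then $P(\partial H)\simeq PH$, and $\dim A_{PH}\leq D(\partial H)$.
\end{lemma}

\begin{proof}
The dual handles have index at least $n+2$, so $\partial H\to H$ is $(n+1)$-connected. Hence the double of $H$ has type $PH$, and it is null-bordant over this type. By Lemma~\ref{lem:local} we get $\Zc(S^d)\,I(tt')=\Zc(\ov H\#t')\circ\Zc(H\#t)$. So the bilinear form which defines $N_{PH}$ factors through $\Zc(\partial H)$.
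\end{proof}

For $H=D^d$ we obtain $A_\pt=\C$. Since $I(\pt,0)=1$, this means that $I$ is multiplicative under wedges. Put $c_k=I(S^k,0)$ for $1\leq k\leq n+1$. Then $c_{n+1}=1$, and $c_k=\langle S^k\times S^{d-k}\rangle$ for $k\leq n$. So all $c_k$ are non-zero by Proposition~\ref{prop:invertible}. Multiplicativity gives, in every $A_L$,
\begin{equation}\label{eq:wedge}
(K\vee S^k,a)\equiv c_k\,(K,a)\,.
\end{equation}
For $H=\natural^m(S^k\times D^{d-k})$, Lemmas~\ref{lem:growth} and~\ref{lem:handlebody} give a constant $C$ such that
\begin{equation}\label{eq:wedgegrowth}
\dim A_{\bigvee^mS^k}\leq C^m\qquad(1\leq k\leq n,\ m\geq1)\,.
\end{equation}

\subsection{Points}

\begin{definition}
A \textsl{point} of a type $L$ is an algebra homomorphism $p\colon A_L\to\C$. An \textsl{extension} of $p$ along $f\colon L\to L'$ is a point $p'$ of $L'$ with $p'\circ f_*=p$.
\end{definition}

For example, $I$ is the unique point of $\pt$. The extensions of $p$ along $f$ are the homomorphisms to $\C$ from the algebra
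\[
Q(f,p)=A_{L'}\big/\big(f_*(\ker p)\big)\,.
\]
By~\eqref{eq:projection}, the linear form $p\circ f^*$ descends to $Q(f,p)$. A non-zero commutative $\C$-algebra of countable dimension has a homomorphism to $\C$. This has two consequences:
\begin{itemize}
\item[(P1)] If $p(f^*1)\neq0$, then $p$ extends along $f$.
\item[(P2)] An idempotent of $Q(f,p)$ which vanishes at all extensions of $p$ is zero.
\end{itemize}

Choose a base point in $F_L$. It is inherited by all types under $L$. We write all homotopy groups multiplicatively. An element $s\in\pi_k(F_L)$, $1\leq k\leq n$, is a based map $S^k\to L$ over $\BSO$. Let $L/s$ be the result of attaching a $(k+1)$-cell along it, and put
\[
[s]:=c_{k+1}^{-1}\,(L/s,0)\in A_L\,.
\]
Then $f_*[s]=[f(s)]$, and~\eqref{eq:wedge} shows that
\begin{equation}\label{eq:absorb}
[s]\cdot(K,a)\equiv(K,a)\qquad\text{if $s$ becomes trivial in $\pi_k(F_K)$.}
\end{equation}
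In particular $[s]$ is idempotent, and $[1]\equiv1$. Moreover $[s''][s][s']\equiv[s][s']$ whenever $s''$ lies in the normal closure of $s$ and $s'$. For a point $p$ of $L$, the set
\[
U_k(p)=\{s\in\pi_k(F_L)\mid p[s]=1\}
\]
is therefore a normal subgroup. We put $G_k(p)=\pi_k(F_L)/U_k(p)$. If $p'$ extends $p$, then the induced map $G_k(p)\to G_k(p')$ is injective.

The use of rank growth in the next lemma follows Schrijver \cite{Sc1}.

\begin{lemma}\label{lem:bounded}
For every point $p$ of every type, $|G_k(p)|\leq C$, with $C$ as in~\eqref{eq:wedgegrowth}.
\end{lemma}

\begin{proof}
Suppose that $s_1,\dots,s_r\in\pi_k(F_L)$ are distinct in $G_k(p)$. For $m\geq r$, let $x_1,\dots,x_m$ be the classes of the spheres in $\bigvee^mS^k$. Consider the $r^{m-r}$ maps $f\colon\bigvee^mS^k\to L$ which send $x_i$ to $s_i$ for $i\leq r$, and each remaining $x_j$ to one of $s_1,\dots,s_r$. For $i\leq r$, the point $p\circ f_*$ takes the value $1$ on $[x_j^{-1}x_i]$ precisely if $f(x_j)=s_i$. So these points are distinct, and hence linearly independent. By~\eqref{eq:wedgegrowth} we have $r^{m-r}\leq C^m$ for all $m\geq r$, and thus $r\leq C$.
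\end{proof}

\begin{proposition}\label{prop:maximal}
There are a type $B$ and a point $p$ of $B$ such that, for $1\leq k\leq n$,
\begin{enumerate}
\item $U_k(p)$ is trivial and $\pi_k(F_B)$ is finite, and
\item for every extension $p'$ of $p$, the map $\pi_k(F_B)\to G_k(p')$ is bijective.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:bounded} we can choose $(L,p)$ such that $\prod_k|G_k(p)|$ is maximal. Then all maps $G_k(p)\to G_k(p')$ to extensions are bijective, and extensions are again maximal. So it suffices to find an extension for which all $U_k$ are trivial.

Suppose that $U_j(p)$ is trivial for $j<k$. Then $\pi_k(F_L)$ is finitely generated. This is clear for $k=1$. For $k>1$ it follows from Serre's finiteness theorem, because $\pi_1(L)$ is finite. The subgroup $U_k(p)$ has finite index, so it is finitely generated as well.

For $s\in U_k(p)$ we have $p(L/s,0)=c_{k+1}\neq0$, so $p$ extends to $L/s$ by (P1). Doing this successively for a finite generating set of $U_k(p)$, we obtain an extension $(L',p')$ such that $F_L\to F_{L'}$ is $k$-connected. For $j\leq k$, the group $U_j(p')$ is then the image of $U_j(p)$, which is trivial. The claim follows by induction on $k$.
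\end{proof}

\subsection{The path integral}

Fix $(B,p)$ as in Proposition~\ref{prop:maximal}. In $T_B$ we have $(B,a)(B,a')=(B,a+a')$. Hence
\[
\omega(a):=p(B,a)
\]
is a character of $\Omega_d(B)$, and $(B,\omega)$ is a gauge datum. Given maps $L\to K$ and $g\colon L\to B$, we write $\Map_g(K,B)$ for the fibre of $\Map(K,B)\to\Map(L,B)$ over $g$.

\begin{proposition}\label{prop:integral}
We have $c_1=|F_B|^{-1}$. For every $t=(K,a)\in T_B$,
\begin{equation}\label{eq:integral}
p(t)=\int_{\rho\in\Map_{\mathrm{id}}(K,B)}\omega(\rho_*a)\,.
\end{equation}
\end{proposition}

\begin{proof}
We first derive a recursion. Let $1\leq k\leq n$, let $i\colon B\to B'=B\vee S^k$ be the inclusion, and let $x\in\pi_k(F_{B'})$ be the class of the new sphere. Consider the idempotents $[x^{-1}h]$ for $h\in\pi_k(F_B)$. By Proposition~\ref{prop:maximal}(2), every extension of $p$ along $i$ takes the value $1$ on exactly one of them. By (P2) they are orthogonal in $Q(i,p)$, and their sum is $1$.

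The new cell in $B'/(x^{-1}h)$ cancels the sphere. So this type is $B$, and the map to it from $B'$ is the retraction $r_h$ which sends $x$ to $h$. For $t'\in T_{B'}$ we thus find
\begin{equation}\label{eq:recursion}
p(i^*t')=\sum_hp\big(i^*([x^{-1}h]\,t')\big)=c_{k+1}^{-1}\sum_{h\in\pi_k(F_B)}p\big((r_h)_*t'\big)\,.
\end{equation}
For $t'=1$, this and~\eqref{eq:wedge} give $c_k=|\pi_k(F_B)|/c_{k+1}$. Since $c_{n+1}=1$, we get
\[
c_k=\prod_{j\geq k}|\pi_j(F_B)|^{(-1)^{j-k}}\,.
\]
In particular $c_1=|F_B|^{-1}$. Also, $c_{k+1}^{-1}$ is the weight of each component of $\Map_{\mathrm{id}}(B',B)\simeq\Omega^kF_B$.

Every map of types $B\to K$ is obtained by attaching finitely many cells of dimensions $1,\dots,n+1$. To see this, represent both types by finite complexes of dimension at most $n+1$ with one vertex, lift the map to these complexes, and form the reduced mapping cylinder. Cells of dimension $n+2$ do not affect the type.

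We prove~\eqref{eq:integral} by induction on the number of cells. If there are none, it is the definition of $\omega$. Otherwise let the first cell have dimension $k$.

Suppose that its attaching map is a non-trivial class $s\in\pi_{k-1}(F_B)$. Then $p(t)=p[s]\,p(t)=0$, by~\eqref{eq:absorb} and Proposition~\ref{prop:maximal}(1). The integral vanishes too, since $B\to K$ has no retraction.

Suppose that the attaching map is trivial. For $k=n+1$ the cell does not change the type and can be omitted. For $k\leq n$ we have $t=i^*t'$ as above, and each $(r_h)_*t'$ has one cell fewer than $t$. Its space of retractions is the fibre of $\Map_{\mathrm{id}}(K,B)\to\Map_{\mathrm{id}}(B',B)$ over $r_h$. So~\eqref{eq:integral} follows from~\eqref{eq:recursion}, the induction hypothesis and Fubini's theorem.
\end{proof}

For $g\colon L\to B$ and $y\in A_L$ we put $y(g):=p(g_*y)$. Proposition~\ref{prop:integral} says that
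\begin{equation}\label{eq:evaluation}
(K,a)(g)=\int_{\rho\in\Map_g(K,B)}\omega(\rho_*a)\,.
\end{equation}

\begin{corollary}\label{cor:formula}
\begin{enumerate}
\item The TQFTs $\Zc$ and $\Zc_{B,\omega}$ have the same invariants.
\item For every type $L$, evaluation embeds $A_L$ into the algebra of functions on the finite set $\pi_0\Map(L,B)$.
\item If $L\to K$ has a retraction, then $(K,0)$ is invertible in $A_L$.
\end{enumerate}
\end{corollary}

\begin{proof}
For $L=\pt$ we have $y(g)=I(y)$ for every $g\in\Map(\pt,B)=F_B$, because $I$ is the only point. Integrating~\eqref{eq:evaluation} over $g$ gives
\[
|F_B|\,I(K,a)=\int_{\rho\in\Map(K,B)}\omega(\rho_*a)\,.
\]
By~\eqref{eq:simple} we have $\Zc(S^d)=c_1^{-1}=|F_B|$, so taking $(K,a)=(PX,[X])$ proves (1). For general $L$ and $y\in R_L$, Fubini's theorem now yields
\begin{equation}\label{eq:trace}
I(y)=|F_B|^{-1}\int_{g\in\Map(L,B)}y(g)\,.
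\end{equation}
If $y(g)=0$ for all $g$, then $I(yy')=0$ for all $y'$, which proves (2). In (3) every $g$ extends to $K$. So $(K,0)(g)>0$ for all $g$, and invertibility follows from (2).
\end{proof}

That the invariants of a finite gauge theory determine its gauge datum was shown in \cite{RSP}. We include a short proof in the present language.

\begin{lemma}\label{lem:unique}
If $\Zc_{B',\omega'}$ has the same invariants as $\Zc_{B,\omega}$, where $\omega'$ is a character of $\Omega_d(B')$, then the two gauge data are equivalent.
\end{lemma}

\begin{proof}
For $g\colon L\to B'$, the right-hand side of~\eqref{eq:evaluation}, formed with $(B',\omega')$, defines an algebra homomorphism $R_L\to\C$. By assumption~\eqref{eq:trace} also holds for $B'$. Taking $L=B$, we obtain two expressions for $I$ as a positive combination of algebra homomorphisms. By linear independence, the same homomorphisms occur in both.

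So evaluation at the identity of $B$ equals evaluation at some $g\colon B\to B'$. Applied to $(B,a)$, this gives $\omega=\omega'\circ g_*$. Applied to $(B/s,0)$ with $s\neq1$, it shows that $g$ does not extend over $B/s$. Hence $g$ is injective on the homotopy groups of the fibres. By symmetry there are injections in the other direction. The groups are finite, so $g$ is an equivalence.
\end{proof}

\section{From invariants to functors}\label{sec:functors}

In this section we show that a normalised TQFT $\Zc$ is determined by its invariants, and we complete the proofs of the main theorems.

\subsection{Negligible morphisms}

For a closed connected $(d-1)$-manifold $Y$ and $y\in R_{PY}$, define
\[
O_y:=\Zc\big((Y\times[0,1])\#y\big)\in\operatorname{End}\Zc(Y)\,.
\]
By Lemma~\ref{lem:local} the map $y\mapsto O_y$ is an algebra homomorphism, so these operators commute. If $Y$ is a boundary component of $W$, then composing $\Zc(W\#y')$ with $O_y$ gives $\Zc(W\#yy')$.

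By definition, the elements of $N_L$ are invisible in closed manifolds. We first show that they are invisible in all bordisms.

\begin{lemma}\label{lem:invisible}
If $W$ is a connected bordism and $y\in N_{PW}$, then $\Zc(W\#y)=0$.
\end{lemma}

\begin{proof}
\textsl{Step 1.} Let $V$ be a connected $(d-1)$-manifold built from handles of index at most $n$. Let $H=V\times[0,1]$ with smoothed corners, and $Y=\partial H$. We treat the bordism $W=\ov H\colon Y\to\varnothing$.

The two faces $V_0,V_1\subset Y$ are disjoint copies of $V$. By Lemma~\ref{lem:handlebody}, the inclusions identify the types of $V_0$, $V_1$, $Y$, $H$ and $\ov H$. Call this type $L$, and put $h=(P(Y\times S^1),0)\in T_L$. The manifold $Y\times S^1$ bounds $H\times S^1$, which has the same type. So it is null-bordant over its own type, and Lemma~\ref{lem:local} gives
\[
\tr O_y=\Zc\big((Y\times S^1)\#y\big)=\Zc(S^d)\,I(hy)\,.
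\]
If $y\in N_L$, then all powers of $O_y$ are traceless, so $O_y$ is nilpotent.

Let $J\subset(0,1)$ be a closed interval. Then $V_1\times J\subset Y\times[0,1]$ is a copy of $H$. Removing its interior and inserting an arbitrary vector $b\in\Zc(Y)$ at the new boundary defines an operator $\Lambda_b$ on $\Zc(Y)$. By Lemma~\ref{lem:local}(2), $O_y$ is a linear combination of cylinders which are modified only inside $V_0\times J$. Since $V_0$ and $V_1$ are disjoint, the two regions can be slid past each other along the cylinder. So $O_y$ commutes with $\Lambda_b$.

For $y\in N_L$ it follows that $\tr(O_y\Lambda_b)=0$ for all $b$. This means that $\Zc(E\#y)=0$, where $E\colon Y\to\varnothing$ is the complement of the interior of $V_1\times J$ in $Y\times S^1$. Now $H\cup_YE=Y\times S^1$ arises from $E$ by attaching handles of index at least $n+2$, and it is null-bordant over its own type. Therefore $E=\ov H\#h$, and we have shown that
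\[
\Zc(\ov H\#hy)=0\qquad\text{for all }y\in N_L\,.
\]

The inclusion $Y\times S^1\subset Y\times D^2$ gives a retraction of $L\to P(Y\times S^1)$. By Corollary~\ref{cor:formula}(3) we can write $1=hh'+y_0$ with $h'\in R_L$ and $y_0\in N_L$. For $y\in N_L$ we obtain
\[
\Zc(\ov H\#y)=\Zc(\ov H\#hh'y)+\Zc(\ov H\#y_0y)=\Zc(\ov H\#y)\circ O_{y_0}\,.
\]
As $O_{y_0}$ is nilpotent, $\Zc(\ov H\#y)=0$.

\textsl{Step 2.} For general $W$, choose a handle decomposition. Let $W_0$ be the union of the handles of index at most $n$, pushed into the interior. Let $V\subset\partial W_0$ be the union of the handles of index at most $n$ in a handle decomposition of $\partial W_0$. All three inclusions $V\subset\partial W_0\subset W_0\subset W$ are $n$-connected. A bicollar of $V$ is thus a submanifold $\ov H\subset W$ as in Step 1, and $f\colon P\ov H\to PW$ is $n$-connected.

We have $f_*f^*=\mathrm{id}$. Indeed, for $K$ under $PW$, the map $K\to K\cup_{P\ov H}PW$ is $n$-connected and has a retraction. This retraction is $(n+1)$-connected, hence an equivalence of types. So $W\#y$ is obtained from $W$ by replacing $\ov H$ with $\ov H\#f^*y$. Since $f^*y\in N_{P\ov H}$, the claim follows from Step 1.
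\end{proof}

A linear combination $v$ of bordisms $\varnothing\to Y$ is \textsl{negligible} if $\Zc(W'\circ v)=0$ for every bordism $W'\colon Y\to\varnothing$. This condition involves only the invariants of closed manifolds.

\begin{proposition}\label{prop:negligible}
If $v$ is negligible, then $\Zc(v)=0$.
\end{proposition}

\begin{proof}
The case $Y=\varnothing$ is trivial. Attaching a $1$-handle between two components of $Y$ is a bordism which $\Zc$ sends to an injective map: its composite with the reverse bordism is a connected sum of cylinders, to which~\eqref{eq:simple} applies. Composition preserves negligibility, so we may assume that $Y$ is connected. By~\eqref{eq:simple} we may also assume that $v=\sum_j\gamma_jW_j$ with all $W_j$ connected.

Put $X_{ij}=W_j\cup_Y\ov W_i$, and define
\[
e_i=(PW_i,0)\in T_{PY}\,,\qquad t_{ij}=\big(PX_{ij},[X_{ij}]\big)\in T_{PW_i}\,.
\]
Both $W_j\#e_i$ and $W_i\#t_{ij}$ are smoothings in the type $PX_{ij}=PW_j\cup_{PY}PW_i$. They are bordant relative to $Y$, because $W_j$ is bordant to $W_i\sqcup X_{ij}$. Therefore
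\[
O_{e_i}\Zc(v)=\Zc(W_i\#y_i)\,,\qquad y_i:=\sum_j\gamma_jt_{ij}\,.
\]
For every $t\in T_{PW_i}$ we have $\Zc(S^d)\,I(y_it)=\Zc\big((\ov W_i\#t)\circ v\big)=0$. So $y_i\in N_{PW_i}$, and Lemma~\ref{lem:invisible} gives $O_{e_i}\Zc(v)=0$.

On the other hand, the image of $e_i$ in $A_{PW_i}$ is $(PW_i\cup_{PY}PW_i,0)$. The fold map is a retraction, so this element is invertible by Corollary~\ref{cor:formula}(3). As $A_{PW_i}$ is finite-dimensional, the element is annihilated by a polynomial $q_i$ with $q_i(0)=1$. By Lemma~\ref{lem:invisible}, $q_i(O_{e_i})\Zc(W_i)=0$.

The product of the commuting operators $q_i(O_{e_i})$ thus fixes $\Zc(v)$ and annihilates every $\Zc(W_j)$. Hence $\Zc(v)=0$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proposition}\label{prop:iso}
Two simple TQFTs of even dimension $d\geq4$ with the same invariants are isomorphic.
\end{proposition}

\begin{proof}
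After rescaling both theories in the same way, we may assume that they are normalised. Linearise $\Bord_d$, and divide by the morphisms which become negligible when their source is moved to the target by duality. Let $\mathcal C$ be the idempotent completion of the additive closure of this quotient. It is the analogue of the categories $\mathcal C_\chi$ of \cite{Me,CMS}. It is rigid symmetric monoidal, its unit has endomorphism algebra $\C$, and it depends only on the invariants.

By Proposition~\ref{prop:negligible} both TQFTs factor through $\mathcal C$. The induced functors are faithful, since a morphism which is sent to zero is negligible. In particular the Hom spaces of $\mathcal C$ are finite-dimensional, and nilpotent endomorphisms have trace zero. The trace pairings are non-degenerate, so every endomorphism algebra has zero Jacobson radical. Hence $\mathcal C$ is semisimple abelian, and both TQFTs are fibre functors on it.

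By \cite[Thm.\,3.2]{DM}, the monoidal isomorphisms between two fibre functors form a non-empty affine scheme. Its coordinate ring is spanned by matrix coefficients. It has countable dimension, because there are only countably many closed $(d-1)$-manifolds up to diffeomorphism. So the scheme has a $\C$-point, which is the required isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:invertible}, every TQFT is a finite direct sum of uniquely determined simple ones. Let $\Zc$ be simple, and choose $\lambda$ such that its rescaling by $\lambda^{-\chi}$ is normalised. By Corollary~\ref{cor:formula}(1), $\Zc$ has the same invariants as $\Zc_{B,\theta}$ with $\theta=\lambda^\chi\omega$. Propositions~\ref{prop:existence} and~\ref{prop:iso} give $\Zc\cong\Zc_{B,\theta}$.

Suppose that $\Zc_{B,\theta}\cong\Zc_{B',\theta'}$, where $\theta'=(\lambda')^\chi\omega'$. Comparing the values of $\langle S^{n+1}\times S^{n+1}\rangle$ shows that $\lambda'=\pm\lambda$. Since $(-1)^\chi$ is a bordism character, we can absorb the sign into $\omega'$. Then Lemma~\ref{lem:unique} shows that the gauge data are equivalent.
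\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:invariants}]
Part (1) follows from Theorem~\ref{thm:main} and Proposition~\ref{prop:existence}. For part (2), write $\Zc\cong\bigoplus_i\Zc_i^{\oplus m_i}$ with pairwise non-isomorphic simple $\Zc_i$. For connected $X$ we have
\[
\Zc(X)=\sum_im_i\,\Zc_i(S^d)\,\langle X\rangle_i\,.
\]
Each function $\langle-\rangle_i$ is multiplicative under connected sum. By~\eqref{eq:simple} it determines $\Zc_i(S^d)$, and by Proposition~\ref{prop:iso} it then determines $\Zc_i$. So these functions are distinct, and hence linearly independent. It follows that the invariants of $\Zc$ determine all $\Zc_i$ and all $m_i$.
\end{proof}

\subsection{Connection to earlier work}\label{subsec:connection}

The closest earlier results are those of Reutter \cite{Re} and Reutter and Schommer-Pries \cite{RSP}. They prove that semisimple even-dimensional theories are stable diffeomorphism invariants. In \cite{RSP} it is moreover shown that finite gauge theories separate the stable diffeomorphism classes which satisfy a finiteness condition. Novey \cite{No} shows that this condition cannot be dropped, again for theories with a semisimplicity property. These results compare how well theories distinguish manifolds, whereas Theorem~\ref{thm:main} identifies the theories themselves. It implies that for oriented theories valued in $\Vect_\C$ and even $d\geq4$, any two closed manifolds which are distinguished by some TQFT are distinguished by a finite gauge theory.

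For $d=4$, the list in Example~\ref{ex:four} is the one suggested by the classification of topological orders due to Lan, Kong and Wen \cite{LKW,LW} and Johnson-Freyd \cite{JF}. These works start from a semisimple higher category of extended operators. Theorem~\ref{thm:main} obtains the gauge group from the functor on $\Bord_4$ alone.

We have not classified odd-dimensional theories, for which Theorem~\ref{thm:kreck} is not available. We also make no claim about super vector spaces or fields of positive characteristic. In those settings $\Zc(Y\times S^1)$ does not determine the dimension of $\Zc(Y)$, and the proofs of Lemmas~\ref{lem:growth} and~\ref{lem:lens} do not apply.

\end{document}
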